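\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\oR}{\overline{R}}
\newcommand{\oP}{\overline{P}}
\newcommand{\oJ}{\overline{J}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\git}{/\!\!/}
\newcommand{\ext}{{\textstyle\bigwedge}}
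\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}

\title{The universal compactified Prym variety and the Friedman--Smith loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use self-dual sheaves to extend the universal Prym variety to a flat projective family over all of $\oR_g$, in every genus. We determine the decomposition theorem for this family, and show that its maximal proper supports are the Friedman--Smith loci.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The degenerations of the Jacobian of a curve of genus $g$ are governed by three results. First, the Torelli map extends to a morphism $\overline{M}_g\to\overline{A}^V_g$ to the second Voronoi compactification~\cite{Nam}. Second, the universal Jacobian extends to a flat family of moduli spaces of sheaves over $\overline{M}_g$~\cite{Cap,Pan}, and in degree $g-1$ this family induces the extended Torelli map~\cite{Ale04}. Third, the cohomology of the singular fibers is determined by that of the smooth ones: every summand in the decomposition theorem has full support. This was proved by Migliorini, Shende and Viviani~\cite{MSV} for fine compactified Jacobians, and by Wu~\cite{Wu} for the intersection complex of the others.

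For the Prym variety of a connected \'etale double cover $\tX\to X$, the first result is false. Friedman and Smith~\cite{FS} found boundary points of the moduli space $\oR_g$ of admissible double covers at which the Prym period map
\[
\overline{p}^V_g:\oR_g\dashrightarrow\overline{A}^V_{g-1}
\]
is undefined. By~\cite{ABH} and~\cite{Vol}, its indeterminacy locus is $\bigcup_{n\geq2}\overline{\FS}_n$, where $\FS_n$ parametrizes covers for which $\tX$ has two smooth invariant components meeting in $n$ pairs of nodes. Resolutions of the period map are studied in~\cite{CGHL}. Zakharov~\cite{Zak} found the minimal one for $g=4$, and asked for a modular interpretation of the resolved Prym map along the lines of~\cite{Ale04}.

There are two earlier approaches to compactifying Prym varieties. Alexeev, Birkenhake and Hulek~\cite{ABH} use degeneration data to attach a ``middle'' compactified Prym variety to each individual cover. They show that it is a limit of non-principally polarized Pryms, and construct finite maps from it to the compactified Jacobian. Markushevich and Tikhomirov~\cite{MT}, Arbarello, Sacc\`a and Ferretti~\cite{ASF}, and Laza, Sacc\`a and Voisin~\cite{LSV} instead take the fixed locus of an involution on a relative compactified Jacobian, for curves on K3 surfaces or for integral curves. Our construction is a version of the second approach, carried out on the moduli stack of sheaves.

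In this paper, we establish the Prym counterparts of the second and third results. For smooth $X$, the line bundles on $\tX$ with norm $\omega_X$ form two torsors $P^+$ and $P^-$ under the Prym variety. Let
\[
f:\oP^{\pm}\to\oR_g
\]
be their closures in the relative compactified Jacobian of $\tX$. We prove in Theorem~\ref{thm:flat} that $\oP^+\sqcup\oP^-$ is the moduli space of semistable \emph{self-dual sheaves}, and that $f$ is flat, with reduced semi-log canonical fibers having trivial dualizing sheaf. No blowup or ramified base change is needed, even along the Friedman--Smith loci. What degenerates badly there is the theta divisor. By Theorem~\ref{thm:theta}, it contains an orbit of the generalized Prym variety over every point of $\bigcup_{n\geq1}\overline{\FS}_n$, while over the complement $\oP^+$ with its theta divisor realizes the extended period map.

Our main result, Theorem~\ref{thm:support}, computes the decomposition theorem for $f$:
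\[
Rf_*\IC_{\oP^\pm}\simeq\bigoplus_G\bigoplus_i\IC\big(R_G,\varepsilon^\pm_G\otimes\ext^iH_G\big)(-|E(G)|)[-2|E(G)|-i].
\]
Here $G$ runs over the connected \emph{bipartite} weighted graphs of genus $g$ with positive vertex genera. The stratum $R_G\subset\oR_g$ consists of the \'etale covers of curves with dual graph $G$ that are nontrivial over each normalized component. The local system $H_G$ is the first cohomology of the product of the Prym varieties of these components, and $\varepsilon_G^\pm$ has rank one. In particular, full support fails, and the maximal proper supports are the components of the loci $\overline{\FS}_n$. The indeterminacy locus of the Prym map can therefore be read off from the topology of a single family over $\oR_g$: it is the union of the maximal proper supports of codimension at least two.

The construction rests on the local description of compactified Jacobians by Casalaina-Martin, Kass and Viviani~\cite{CKV}, together with a lifting lemma for closed walks in a graph with involution. To restrict the supports, we use Ng\^o's inequality~\cite{Ngo} in the form given by Maulik and Shen~\cite{MS}. To find the summands, we compare weights as in~\cite{MSV}. The additional summands come from Mumford's parity invariant~\cite{Mum}, which on a reducible curve can be distributed among the components in several ways.

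We note that this does not fully answer the question in~\cite{Zak}. We interpret the period map in terms of sheaves away from the loci $\overline{\FS}_n$ and extend the family across them, but we do not interpret the points of the exceptional divisors of a resolution.

\section{Double covers, compactified Jacobians, and self-dual sheaves}

This section fixes notation and collects the facts that we use about admissible covers and torsion-free sheaves. We work over $\CC$, assume that $g\geq2$, and treat $\oR_g$ and $\overline{M}_g$ as smooth Deligne--Mumford stacks.

\subsection{Admissible double covers}

A point of $\oR_g$ is a stable curve $\tX$ of genus $2g-1$ with an involution $\iota$ whose only fixed points are nodes, at which the branches are not exchanged~\cite{Bea}. We write $X=\tX/\iota$, and denote the map of dual graphs by $\tG\to G$. A vertex or edge of $G$ is \emph{dilated} if it has one preimage and \emph{free} if it has two. The covers with given $\tG\to G$ form a stratum of codimension $|E(G)|$, locally cut out by smoothing parameters $t_e$, $e\in E(G)$. For $n\geq1$, the stratum $\FS_n$ is the one for which $G$ consists of two dilated vertices joined by $n$ free edges, with any vertex genera.

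Let $\Pic^0$ be the semiabelian scheme over $\oR_g$ of line bundles of multidegree zero on $\tX$. The fixed locus of $-\iota^*$ on $\Pic^0$ is smooth over $\oR_g$. Its fiberwise identity component is a semiabelian scheme $\Prym\to\oR_g$ of relative dimension
\[
d=g-1.
\]
The torus rank of a fiber is the dimension of the anti-invariant part of $H^1(\tG,\QQ)$, which is
\begin{equation}\label{eq:delta}
\delta=\#\{\text{free edges of }G\}-\#\{\text{free vertices of }G\}.
\end{equation}

\subsection{Compactified Jacobians}\label{subsec:jac}

By a \emph{sheaf} on a stable curve $C$ we mean a torsion-free sheaf $F$ of rank one on every component, with $\chi(F)=0$. It is \emph{semistable} if $\chi(F')\leq0$ for every subsheaf $F'\subset F$. Semistable sheaves on stable curves of genus $2g-1$ form a smooth algebraic stack $\cJ$. This stack has a relative good moduli space $\oJ$, projective over $\overline{M}_{2g-1}$, whose points are the polystable sheaves~\cite{Cap,Pan}. The sheaves with $h^0(F)>0$ form the support of a relatively ample Cartier divisor $\Theta\subset\oJ$~\cite{Ale04}.

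Let $\Sigma$ be the set of nodes at which $F$ is not locally free. Then $F$ is the pushforward of a line bundle on the partial normalization $C_\Sigma$. Let $\Gamma$ be the connected graph whose vertices are the connected components of $C_\Sigma$ and whose edge set is $\Sigma$. We have
\[
T=\Aut F=\GG_m^{V(\Gamma)},
\]
and we denote the coordinate characters of $T$ by $\chi_v$. If $F$ is polystable, then the stabilizer of $[F]\in\oJ$ in $\Pic^0(C)$ is the kernel of $\Pic^0(C)\to\Pic^0(C_\Sigma)$, which is the torus $H^1(\Gamma,\GG_m)$.

\begin{proposition}[Sections 3--5 in~\cite{CKV}]\label{prop:CKV}
The miniversal deformation space of $(C,F)$ has formal coordinates $x_h$, indexed by the oriented edges $h$ of $\Gamma$, and $w_j$, with the following properties.
\begin{enumerate}
\item The function $x_h$ has $T$-weight $\chi_{\mathrm{head}(h)}-\chi_{\mathrm{tail}(h)}$, and the $w_j$ are invariant.
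\item The smoothing parameter of a node in $\Sigma$ with orientations $h$ and $\bar h$ is $x_hx_{\bar h}$. The remaining coordinates on the deformation space of $C$ are among the $w_j$.
\end{enumerate}
\end{proposition}

\subsection{Self-dual sheaves}\label{subsec:selfdual}

For a sheaf $F$ on $\tX$, set
\[
\tau F=\mathcal{H}om(\iota^*F,\omega_{\tX}).
\]
This operation commutes with base change and preserves semistability. Biduality and the natural action of $\iota$ on differentials identify $\tau\tau F$ with $F$.

\begin{definition}
A \emph{self-dual sheaf} is a sheaf $F$ on $\tX$ with an isomorphism $q:F\to\tau F$ that is symmetric, in the sense that $\iota^*\big(q(u,\iota^*u')\big)=q(u',\iota^*u)$ for local sections $u,u'$ of $F$. We denote by $\cP\to\oR_g$ the stack of semistable self-dual sheaves.
\end{definition}

\begin{lemma}\label{lem:fixednode}
A self-dual sheaf is locally free at every node fixed by $\iota$.
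\end{lemma}

\begin{proof}
Otherwise, near this node $F$ is the pushforward of a line bundle $L$ on the normalization, and $q$ is a perfect pairing of $L$ and $\iota^*L$ with values in the regular differentials of the normalization. Let $u$ generate $L$ on one branch. Then $q(u,\iota^*u)$ is an invariant differential that does not vanish at a fixed point of $\iota$. This is impossible, because $\iota$ acts by $z\mapsto-z$ on the branch.
\end{proof}

If $\tX\to X$ is \'etale and $F$ is a line bundle, then $q$ is the same as an isomorphism $\Nm F\simeq\omega_X$. For smooth $X$, Mumford~\cite{Mum} proved the following. The variety $\Nm^{-1}(\omega_X)$ has two components $P^+$ and $P^-$, on which $h^0$ is respectively even and odd. They are exchanged by the \emph{Mumford twist}
\[
F\mapsto F(p-\iota p),\qquad p\in\tX.
\]
Finally, $\Theta|_{P^+}=2\Xi$ for a divisor $\Xi$ that defines the principal polarization.

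\section{The compactified Prym variety and the period map}

In this section, we find the local structure of $\cP$, construct the family $\oP^\pm$, and compare it with the Prym period map.

\subsection{The local structure}\label{subsec:local}

Fix $b=(\tX,\iota)\in\oR_g$. Choose an affine \'etale chart $B'$ of $\overline{M}_{2g-1}$ at $\tX$ such that $\iota$ acts on $B'$ and on its universal curve. After shrinking, the fixed locus $B\subset B'$ is an \'etale chart of $\oR_g$ at $b$. The operation $\tau$ defines an action of $\mu_2$ on $\cJ_{B'}$ covering the action on $B'$. By definition, its stack of fixed points is $\cP_B$.

The forgetful map $\cP_B\to\cJ_B$ is affine, because the symmetric isomorphisms form a closed subscheme of $\mathrm{Isom}(F,\tau F)$. Hence $\cP_B$ has a good moduli space $\oP_B$, affine over $\oJ_B$~\cite[Lemma 4.14]{Alp}. These spaces glue to a relative good moduli space $\oP\to\oR_g$.

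We describe $\cP_B$ over a neighborhood of a point $[F]\in\oJ_b$, where $F$ is polystable. It is empty there unless $F\simeq\tau F$, which we now assume. The stabilizer of $F$ in $[\cJ_{B'}/\mu_2]$ is an extension
\[
1\to T\to\widehat T\to\mu_2\to1.
\]
The elements of $\widehat T\setminus T$ are the isomorphisms $F\to\tau F$, and those of order two are the symmetric ones. All of them act on $T$ by $(\lambda_v)\mapsto(\lambda_{\iota v}^{-1})$.

We apply~\cite[Theorem 4.12]{AHR}, which states that, \'etale locally on its good moduli space, a stack with affine diagonal is the quotient of an affine scheme by the stabilizer of a given closed point. Thus $[\cJ_{B'}/\mu_2]$ is locally $[U/\widehat T]$, where $U$ is smooth and affine with a fixed point $0$. The two double covers $\cJ_{B'}$ and $[U/T]$ of this stack agree at the closed point. Their difference therefore descends to the good moduli space near that point~\cite[Theorem 10.3]{Alp}, and they agree after a further \'etale localization. Let $W$ be the tangent space of $U$ at $0$. By Luna's slice theorem~\cite{Lun}, we may also assume that
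\begin{equation}\label{eq:luna}
U=W\times_{W\git T}U\git T
\end{equation}
equivariantly for $\widehat T$, with $U\git T\to W\git T$ \'etale.

The fixed stack of $\mu_2$ on $[U/T]$ is the quotient by $T$ of the scheme of pairs $(u,s)$, where $s\in\widehat T\setminus T$ is an involution and $su=u$. If there is no such involution, then this stack is empty. Suppose that $s$ is one. Then $\lambda s$ is an involution if and only if $\lambda_v=\lambda_{\iota v}$ for all $v$, while $\mu s\mu^{-1}=(\mu_v\mu_{\iota v})_v\,s$. Hence the involutions form a single conjugacy class, and locally
\begin{equation}\label{eq:fixedstack}
\cP_B=[U^s/T^s],\qquad T^s=\{\lambda\in T:\lambda_{\iota v}=\lambda_v^{-1}\text{ for all }v\}.
\end{equation}

In this case $F$ is self-dual, so by Lemma~\ref{lem:fixednode} the set $\Sigma$ consists of $n$ pairs of nodes exchanged by $\iota$. We adapt the coordinates of Proposition~\ref{prop:CKV} to $s$. Choose one node in each pair, with orientations $h_i$ and $\bar h_i$, and choose the smoothing parameters of a pair so that $\iota$ exchanges them. By unique factorization, $s^*x_{h_i}$ and $s^*x_{\bar h_i}$ are unit multiples of the two coordinates at the other node, and we use them in place of those coordinates. We choose the $w_j$ to be eigenfunctions of $s$. We then have
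\[
s^*x_h=x_{h^*},\qquad\mathrm{tail}(h^*)=\iota\,\mathrm{head}(h),\quad\mathrm{head}(h^*)=\iota\,\mathrm{tail}(h),
\]
where $h^*$ is an orientation of the node conjugate to that of $h$. Restricting to $U^s$, we obtain the following statement.

\begin{proposition}\label{prop:local}
The smooth scheme $U^s$ has formal coordinates $a_i=x_{h_i}$ and $b_i=x_{\bar h_i}$ for $i=1,\ldots,n$, together with the $s$-invariant $w_j$. The group $T^s$ acts on $a_i$ and $b_i$ with opposite weights and fixes the $w_j$. The map to $B$ is given by $t_i=a_ib_i$ and by a subset of the $w_j$.
\end{proposition}

The next lemma compares the quotients of $U^s$ and $U$.

\begin{lemma}\label{lem:walk}
The restriction map $\CC[W]^T\to\CC[W^s]^{T^s}$ is surjective.
\end{lemma}

\begin{proof}
It suffices to lift a nonconstant $T^s$-invariant monomial $m$ in the $a_i$ and $b_i$. Each factor of $m$ has two lifts $x_h$ and $x_{h^*}$. We claim that some of the factors can be lifted so that their edges form a closed directed walk in $\Gamma$. The product of these lifts is $T$-invariant, so the lemma follows by induction on the degree.

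The character group of $T^s$ is generated by the $\chi_v$, subject to $\chi_{\iota v}=-\chi_v$. It has a summand $\ZZ$ for each pair of exchanged vertices and a summand $\ZZ/2\ZZ$ for each fixed vertex. Start with a lift of any factor of $m$. Suppose that we have lifted some factors to a directed walk from $v_0$ to $v\neq v_0$. The unused factors have total weight $\chi_{v_0}-\chi_v$.

If $\iota v\neq v$, then the coefficient of $\chi_v$ in this weight is $-1$ or $-2$. So some unused factor $x_h$ has $\mathrm{tail}(h)=v$ or $\mathrm{head}(h)=\iota v$. If $\iota v=v$, then the coefficient is nonzero in $\ZZ/2\ZZ$, and the same conclusion holds. In both cases $h$ or $h^*$ starts at $v$ and prolongs the walk. There are finitely many factors, so the walk eventually returns to $v_0$.
\end{proof}

\subsection{The universal compactified Prym variety}

We can now construct the family.

\begin{theorem}\label{thm:flat}
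The stack $\cP$ is smooth, and its relative good moduli space $\oP$ has the following properties.
\begin{enumerate}
\item The map $\oP\to\oJ\times_{\overline{M}_{2g-1}}\oR_g$ is a closed immersion. Its image is the disjoint union of the closures $\oP^+$ and $\oP^-$ of $P^+$ and $P^-$.
\item The map $f:\oP^\pm\to\oR_g$ is flat and projective. Its total space is normal with Gorenstein toric singularities. Its fibers are connected, reduced, Gorenstein and semi-log canonical, of pure dimension $g-1$.
\item The semiabelian scheme $\Prym$ acts on $\oP^\pm$ with affine stabilizers, and
\[
\omega_{\oP^\pm/\oR_g}\simeq f^*\det(\Lie\Prym)^\vee.
\]
In particular, every fiber has trivial dualizing sheaf.
\end{enumerate}
\end{theorem}

\begin{proof}
Smoothness follows from~\eqref{eq:fixedstack}. By~\eqref{eq:luna}, the scheme $U^s$ is closed in $W^s\times_{W\git T}U\git T$. Taking invariants is exact, so Lemma~\ref{lem:walk} shows that $U^s\git T^s\to U\git T$ is a closed immersion. Hence $\oP$ is closed in the compactified Jacobian, and is projective over $\oR_g$.

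Let $\Lambda\subset\ZZ^n$ be the lattice of relations among the $T^s$-weights of $a_1,\ldots,a_n$, and let
\[
Y=\Spec\CC[a_i,b_i]^{T^s}=\Spec\CC[M],\qquad M=\{(\alpha,\beta)\in\ZZ_{\geq0}^n\times\ZZ_{\geq0}^n:\alpha-\beta\in\Lambda\}.
\]
By Proposition~\ref{prop:local} and Artin approximation, the map $\oP\to\oR_g$ is \'etale locally at $[F]$ the product of a smooth map and of the toric map
\begin{equation}\label{eq:model}
t=(a_1b_1,\ldots,a_nb_n):Y\to\mathbb{A}^n.
\end{equation}
The ring $\CC[a_i,b_i]$ is flat over $\CC[t_i]$ with reduced fibers. Both properties pass to the ring of invariants, so they hold for~\eqref{eq:model}.

The monoid $M$ is saturated. Its interior elements are those with all coordinates positive, and they form the set $(1,\ldots,1)+M$. So the ideal of the reduced toric boundary, which is also the canonical module of $Y$, is generated by $t_1\cdots t_n$. Therefore $Y$ is normal and Gorenstein, the fibers of~\eqref{eq:model} are Gorenstein, and the pair $(Y,\sum\operatorname{div}t_i)$ is log canonical. By adjunction~\cite[Theorem 4.54]{Kol}, the fibers are semi-log canonical.

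By flatness, the part $P^+\sqcup P^-$ of $\oP$ lying over smooth covers is dense. Since $\oP$ is normal, the closures $\oP^+$ and $\oP^-$ are disjoint. Their fibers are connected by Zariski's connectedness theorem. This proves (1) and (2).

The group scheme $\Prym$ is smooth over $\oR_g$ and preserves $P^\pm$, so it preserves $\oP^\pm$. The stabilizer of $[F]$ is a subgroup of the torus $H^1(\Gamma,\GG_m)$, and has dimension
\[
k=\dim H^1(\Gamma,\QQ)^-=n-\dim T^s.
\]
Since $\Gamma$ is connected, $T^s$ acts on the $a_i$ with kernel $\{\pm1\}$, and so $k=\rk\Lambda$. Suppose that $k>0$, and write a nonzero element of $\Lambda$ as $\alpha-\beta$, with $\alpha,\beta\geq0$ of disjoint supports. Then $a^\alpha b^\beta$ and $a^\beta b^\alpha$ are nonzero on the central fiber of~\eqref{eq:model}, but their product vanishes there. So $f$ is not smooth at $[F]$.

It follows that the stabilizers are finite on the smooth locus of $f$. On this locus, the action therefore identifies the relative tangent bundle with $f^*\Lie\Prym$. The complement has codimension at least two, because the general fiber is smooth and all fibers are reduced. Since $\oP^\pm$ is normal, the resulting isomorphism of line bundles extends, which proves (3).
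\end{proof}

Let $p$ be a smooth point on an $\iota$-invariant irreducible component of $\tX$, and extend it to a local section of the universal curve. Then $\cO(p-\iota p)$ has multidegree zero on all nearby curves, so it acts on $\oJ$. It exchanges $P^+$ and $P^-$, and hence their closures. We will use this repeatedly: \emph{a Mumford twist on an invariant component exchanges $\oP_b^+$ and $\oP_b^-$}. We also note that $\oP^-\subset\Theta$, so a self-dual sheaf with no sections lies in $\oP^+$.

\subsection{The theta divisor and the period map}

Alexeev~\cite{Ale02} constructed a proper stack $\overline{\mathrm{AP}}_d$ with finite stabilizers, parametrizing principally polarized stable semiabelic pairs $(A,\Xi)$. The normalization of its main component has coarse space $\overline{A}_d^V$. For such a pair, $\Xi$ is an ample Cartier divisor, and $(A,\epsilon\Xi)$ is a stable pair in the sense of~\cite{Kol} for small $\epsilon>0$~\cite{Ale96}. The following theorem is the analogue of the main result of~\cite{Ale04}. The locus in its statement, including $\FS_1$, also arises in the analysis of degeneration data in~\cite{ABH,Vol}.

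\begin{theorem}\label{thm:theta}
Let $b\in\oR_g$.
\begin{enumerate}
\item If $b\in\overline{\FS}_n$ for some $n\geq1$, then $\Theta$ contains an orbit of $\Prym_b$ in $\oP_b^+$.
\item Otherwise, $(\oP_b^+,\Theta|_{\oP_b^+})\simeq(A,2\Xi)$, where $(A,\Xi)$ is the stable semiabelic pair corresponding to $\overline{p}_g^V(b)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $b\in\FS_n$, and let $\nu:\tX_1\sqcup\tX_2\to\tX$ be the normalization. Choose self-dual line bundles $L_i$ on $\tX_i$ with no sections. Then $\nu_*(L_1\oplus L_2)$ lies in $\oP_b^+$, and so does the sheaf obtained from it by one Mumford twist on each component. Both summands of the latter sheaf are odd, and they stay odd under the action of $\Prym_b$. So its orbit lies in $\Theta$. The set of points of $\oP^+$ whose orbit lies in $\Theta$ is closed, because $\Prym\to\oR_g$ is smooth. Since $f$ is proper, (1) follows.

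Let $R^\circ$ be the complement of $\bigcup_{n\geq1}\overline{\FS}_n$. We first show that $\Theta$ contains no orbit in $\oP_b^+$ if $b\in R^\circ$ and $X$ has one node. Since $b\notin\FS_1$, either $\tX$ is irreducible, or it has a pair of exchanged components.

Suppose that $\tX$ is irreducible. Let $F$ be self-dual with $r=h^0(F)>0$, and let $p$ be general. Then $h^0(F(-\iota p))=r-1$, so $h^0(F(p))=h^1(F(-\iota p))=r$ by duality. Since $\iota p$ is not a base point of $F(p)$, we get $h^0(F(p-\iota p))=r-1$. After $r$ twists we reach a sheaf with no sections, which lies in $\oP_b^+$. If $F\in\oP_b^+$, then $r$ must be even. The product $\cO(p-\iota p+p'-\iota p')$ of two twists lies in $\Prym_b$, as we see by moving $p'$ to $\iota p$. So the orbit of $F$ is not contained in $\Theta$.

Suppose that $\tX$ has two exchanged components. Then $\delta=0$ by~\eqref{eq:delta}, so $\Prym_b$ is an abelian variety acting with finite stabilizers, and the connected fiber $\oP_b^+$ is a single orbit. Choose a line bundle $L$ with $h^0=h^1=0$ on one of the exchanged components, the line bundle $\tau L$ on the other, and a self-dual line bundle with no sections on the invariant component, if there is one. The direct sum of their pushforwards is a point of $\oP_b^+\setminus\Theta$.

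The log canonical centers of $\oP_b^+$ are invariant under the connected group $\Prym_b$. So $\Theta$ contains none of them, and $(\oP^+,\epsilon\Theta)$ is a family of stable pairs over the codimension one points of $R^\circ$.

The pairs $(P^+,\Xi)$ define a map $R_g\to\overline{\mathrm{AP}}_d$. The normalization of $R^\circ\times\overline{\mathrm{AP}}_d$ in $R_g$ is proper and surjective over $R^\circ$. It is also quasi-finite over $R^\circ$, because $\overline{p}_g^V$ is regular there~\cite{ABH,Vol}. Let $R'$ be an \'etale atlas of this normalization. Over the normal scheme $R'$ we have two flat projective families, namely the pullbacks of $(\oP^+,\Theta)$ and of the universal pair $(\mathcal{A},2\Xi)$. They agree over the smooth covers. By uniqueness of stable limits~\cite[Proposition 2.50]{Kol}, they agree outside a subset of $R'$ of codimension at least two. By flatness, both total spaces have depth at least two along the preimage of this subset. Hence the relative section algebras of the ample divisors $\Theta$ and $2\Xi$ are isomorphic over all of $R'$, compatibly with the defining sections. Taking $\mathrm{Proj}$ proves (2).
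\end{proof}

\section{The support theorem}

We now compute $Rf_*\IC_{\oP^\pm}$, which is the main result of the paper. We work with Saito's Hodge modules~\cite{Sai}. For a variation of Hodge structure $\cL$ on a smooth locally closed substack $Z$, we write $\IC(Z,\cL)$ for the intersection complex on the closure of $Z$, shifted so that it restricts to $\cL$ in degree zero. We normalize $\IC_{\oP^\pm}$ in the same way.

\subsection{Independent strata}\label{subsec:independent}

Let $G$ be a connected weighted graph of genus $g$ with positive vertex genera, with vertex set $V$ and edge set $E$, and let $n=|E|$. We denote by $R_G\subset\oR_g$ the stratum of covers with dual graph $G$ for which every vertex is dilated and every edge is free, and call it an \emph{independent stratum}. The strata whose closures meet $R_G$ are the strata $R_{G'}$ for the edge contractions $G'$ of $G$. Over $R_G$, the normalized components form connected \'etale double covers $\tX_v\to X_v$. They define a variation of Hodge structure
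\[
H_G=\bigoplus_{v\in V}H^1(\tX_v,\QQ)^-,\qquad\rk H_G=2\sum_{v\in V}(g(v)-1)=2(d-n).
\]

For $b\in R_G$ and $S\subset E$, let $\tX_S\to X_S$ be the \'etale cover obtained by normalizing the nodes over $S$, and set
\[
N_S=\{L\in\Pic\tX_S:\Nm L\simeq\omega_{X_S}\}.
\]
For each vertex $v$, let $m_v$ be a Mumford twist at a point of $\tX_v$ that is smooth on $\tX$.

\begin{lemma}\label{lem:fibers}
Let $b\in R_G$.
\begin{enumerate}
\item Pushforward defines a bijective morphism $\bigsqcup_{S\subset E}N_S\to\oP_b$.
\item The twists $m_v$ generate a simply transitive action of $(\ZZ/2\ZZ)^V$ on the set of components of $N_S$. Each component is a torsor under an extension of $\prod_v\Prym(\tX_v/X_v)$ by a torus of dimension $n-|S|$.
\item The space $\oP$ has finite quotient singularities along $\oP_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The self-dual sheaves on $\tX$ are exactly the pushforwards of the line bundles $L\in N_S$. Since all irreducible components are invariant, the multidegree of $L$ is half that of $\omega_{\tX_S}$. So $L$ is stable on each connected component of $\tX_S$, and its pushforward is polystable. This proves (1). Every vertex of $\Gamma$ is fixed by $\iota$, so $T^s$ is finite, which proves (3).

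The variety $N_S$ is a torsor under the kernel of the surjection $\Nm:\Pic^0\tX_S\to\Pic^0X_S$. On the toric parts, the norm multiplies the gluing parameters at two conjugate nodes, and it squares the scalars attached to the vertices. It is therefore surjective on the toric parts, and its kernel there is the image of $\GG_m^{E\setminus S}$, a torus of dimension $n-|S|$. On each $\Pic^0\tX_v$, the kernel of the norm has two components, which differ by $m_v$~\cite{Mum}. The snake lemma gives (2).
\end{proof}

The irreducible components of $\oP_b$ are the closures of the components of $N_\emptyset$. Since each $m_v$ exchanges $\oP_b^+$ and $\oP_b^-$, the irreducible components of $\oP_b^\pm$ form a torsor under the subgroup of $(\ZZ/2\ZZ)^V$ of elements of even weight. This subgroup has order $2^{|V|-1}$, and is generated by the products $m_vm_w$ over the edges $vw$ of $G$.

\begin{definition}\label{def:eps}
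Consider the local system on $R_G$ whose fiber is the $\QQ$-vector space with basis the irreducible components of $\oP_b^\pm$. We denote by $\varepsilon_G^\pm$ the subsystem on which $m_vm_w$ acts by $-1$ for every edge $vw$ of $G$.
\end{definition}

The local system $\varepsilon_G^\pm$ has rank one if $G$ is bipartite, and is zero otherwise. We count the graph with one vertex and no edges as bipartite. Its stratum is $R_g$.

\begin{theorem}\label{thm:support}
For $f:\oP^\pm\to\oR_g$, there is an isomorphism
\[
Rf_*\IC_{\oP^\pm}\simeq\bigoplus_G\bigoplus_{i=0}^{2(g-1-|E(G)|)}\IC\big(R_G,\varepsilon_G^\pm\otimes\ext^iH_G\big)(-|E(G)|)[-2|E(G)|-i],
\]
where $G$ runs over the connected bipartite weighted graphs of genus $g$ with positive vertex genera. It respects the Hodge module structures on the perverse cohomology sheaves.
\end{theorem}

We fix the sign and write $K=Rf_*\IC_{\oP^\pm}$. By the decomposition theorem, $K$ is a sum of shifts of pure Hodge modules. This holds over the stack $\oR_g$ as well, since the decomposition by strict support is \'etale local and the complex splits by relative hard Lefschetz. We first restrict the possible supports, and then compute the summand on each of them.

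\subsection{The possible supports}

We use the following form of Ng\^o's inequality. It is proved in~\cite{MS} over finite fields, and transferred to $\CC$ by spreading out in Section 1 of that paper.

\begin{theorem}[Theorem 1.1 in~\cite{MS}]\label{thm:MS}
Let $f:M\to B$ be a proper map of quasi-projective varieties, with $M$ of pure dimension $\dim B+d$. Let a smooth commutative group scheme over $B$, with connected fibers of dimension $d$ and polarizable Tate module, act on $M$ with affine stabilizers. Assume that $R^if_*\IC_M=0$ for $i>2d$. Then every support $Z$ of $Rf_*\IC_M$ satisfies $\operatorname{codim}Z\leq\delta_Z$, where $\delta_Z$ is the dimension of the affine part of the group over a general point of $Z$.
\end{theorem}

\begin{lemma}\label{lem:bound}
We have $H^i(\oP_b^\pm,\IC_{\oP^\pm})=0$ for all $b\in\oR_g$ and $i>2d$.
\end{lemma}

\begin{proof}
Consider the local model~\eqref{eq:model}, which has relative dimension $k=\rk\Lambda$. The cone of $Y$ is generated by the coordinate functionals $\alpha_i$ and $\beta_i$, and $t$ sends both of them to the $i$th basis vector. Choose a projective simplicial subdivision of this cone with no new rays, and let $\rho:Y'\to Y$ be the corresponding toric map. Every cone of $Y'$ maps onto a face of the orthant, so all fibers of $Y'\to\mathbb{A}^n$ have dimension $k$.

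Let $O$ be a torus orbit in $t^{-1}(0)$. The fibers of $\rho$ over $O$ have dimension at most $k-\dim O$. Since $Y'$ has finite quotient singularities, $\IC_Y$ is a direct summand of $R\rho_*\QQ$. Hence its stalks along $O$ vanish in degrees above $2(k-\dim O)$. Taking the smooth factor into account, we see that the support of $\mathcal{H}^j(\IC_{\oP^\pm})$ meets $\oP_b^\pm$ in dimension at most $d-j/2$. So this sheaf has no cohomology on $\oP_b^\pm$ in degrees above $2d-j$, and the hypercohomology spectral sequence proves the lemma.
\end{proof}

\begin{proposition}\label{prop:supports}
Every support of $K$ is the closure of a connected component of an independent stratum.
\end{proposition}

\begin{proof}
The Tate module of $\Prym$ is, up to a twist, the anti-invariant part of $H^1(\tX)$. The cup product is $\iota$-invariant, and its radical is the toric part $H^1(\tG)$, so it polarizes this Tate module. By Theorem~\ref{thm:flat} and Lemma~\ref{lem:bound}, we can apply Theorem~\ref{thm:MS} on the \'etale charts of $\oR_g$. Let $Z$ be a support whose general point lies in the stratum of $\tG\to G$. By~\eqref{eq:delta},
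\[
|E(G)|\leq\operatorname{codim}Z\leq\#\{\text{free edges}\}-\#\{\text{free vertices}\}.
\]
So all edges are free, all vertices are dilated, and $Z$ has the dimension of the stratum.
\end{proof}

\subsection{The summands}

We will need to know how the components of the fibers behave near a point $b\in R_G$. The locus of line bundles in $\oP$ is smooth over a neighborhood of $b$ and dense in each of its fibers. Choose a local section $\xi$ of this locus, and extend the twists $m_v$ to the neighborhood. By Lemma~\ref{lem:fibers}, we have the following:
\begin{itemize}
\item[$(*)$] Over a nearby point of the stratum $R_{G'}$ of a contraction $G'$ of $G$, the sections $m^x\xi$, for $x\in(\ZZ/2\ZZ)^V$, meet every component of the fiber. Two of them meet the same component if and only if their exponents have the same image in $(\ZZ/2\ZZ)^{V(G')}$.
\end{itemize}

A \emph{cut} of $G$ is the set of edges joining a subset of $V$ to its complement. Since $G$ is connected, it has $2^{|V|-1}$ cuts, including the empty one. A subset $S\subset E$ is a cut if and only if the contraction of $G$ along $E\setminus S$ is bipartite.

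\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $Z$ be a connected component of an independent stratum $R_G$, and let $K_Z$ be the sum of the summands of $K$ with support $\overline Z$. By Proposition~\ref{prop:supports}, it suffices to determine each $K_Z$. We argue by induction on $n=|E|$, so we assume that the summands whose support strictly contains $\overline Z$ are as stated. After replacing $Z$ with a dense open subset, we have
\[
K_Z|_Z=\bigoplus_j\cL^j[-j],
\]
where $\cL^j$ is a polarizable variation of Hodge structure of weight $j$. These variations determine $K_Z$.

We compute in the Grothendieck ring of graded-polarizable variations of mixed Hodge structure on $Z$. This ring is graded by weight, and a pure variation is determined by its class, because it is semisimple. Let $\LL=[\QQ(-1)]$, let $\mathcal{F}$ be the subring generated by the variations of type $(0,0)$ with finite monodromy, and set
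\[
\eta=\sum_i(-1)^i\big[\ext^iH_G\big].
\]
Taking the ranks of the coefficients defines a map $\rk:\mathcal{F}[\LL]\to\ZZ[\LL]$.

\emph{Step 1: the whole complex.} By Lemma~\ref{lem:fibers}(3), we have $\IC_{\oP^\pm}=\QQ$ near $f^{-1}(Z)$. So $[K|_Z]$ is the sum of the classes of the compactly supported cohomology of the pieces in Lemma~\ref{lem:fibers}(1) that lie in $\oP^\pm$. The pairs consisting of a subset $S$ and a component of $N_S$ form a finite \'etale cover of $Z$. Over this cover, each piece is a torsor under a semiabelian scheme whose abelian part has first cohomology $H_G$, and whose torus has finite monodromy. For each $S$ there are $2^{|V|-1}$ pieces of the given sign. By the projection formula,
\begin{equation}\label{eq:total}
[K|_Z]=\eta\cdot c,\qquad\rk c=2^{|V|-1}\sum_{S\subset E}(\LL-1)^{n-|S|}=2^{|V|-1}\LL^n,
\end{equation}
where $c\in\mathcal{F}[\LL]$ has degree at most $n$.

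\emph{Step 2: the larger supports.} By induction, the local branches at $b\in Z$ of the supports strictly containing $\overline Z$ are the coordinate subspaces
\[
D_S=\{t_e=0:e\in S\},\qquad S\subsetneq E\text{ a cut}.
\]
Fix such an $S$, and let $G'$ be the contraction of $G$ along $E\setminus S$. The stratum $R_{G'}$ meets $D_S$ in the complement of the hyperplanes $t_e=0$, $e\notin S$. By $(*)$, the local system $\varepsilon_{G'}^\pm$ is constant on this complement.

For $e\notin S$, let $\gamma_e$ be the vanishing cycle of one of the two nodes over $e$, and let $\sigma_e=\gamma_e-\iota\gamma_e$. By the Picard--Lefschetz formula, the monodromy of $H_{G'}$ around $t_e=0$ is
\[
y\mapsto y\pm\tfrac12\langle y,\sigma_e\rangle\sigma_e.
\]
The relations among the vanishing cycles are generated by the boundaries of the irreducible components of $\tX_S$. These components are invariant, so there is no anti-invariant relation. Hence the $\sigma_e$ are linearly independent, and they are pairwise orthogonal. It follows that, near $b$, the local system $H_{G'}$ splits as
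\[
H_{G'}=H_0\oplus\bigoplus_{e\notin S}H_e,
\]
where $H_0$ is constant, and $H_e$ is pulled back from a nontrivial unipotent local system of rank two on the punctured $t_e$-disc.

Therefore $\ext^\bullet H_{G'}$ is a sum of external tensor products of local systems on discs and punctured discs. Intersection complexes commute with external products, and on a disc they are ordinary direct images. So the stalk of $\IC(\ext^iH_{G'})$ on the branch $D_S$ at $b$ is concentrated in degree zero. It is the space of monodromy invariants, with the mixed Hodge structure induced from the limit.

The graded pieces of the limit of $H_{G'}$ are $H_G$ in weight one, and Tate variations with finite monodromy along $Z$ in weights zero and two. The logarithms of the monodromies are morphisms of mixed Hodge structures, and on the graded pieces they vanish on $H_G$. So the class of the invariants is $\eta$ times a Tate class with finite monodromy. The invariants of $\ext^\bullet H_e$ consist of one line in each of the degrees $0$, $1$ and $2$, of weights $0$, $0$ and $2$. They contribute a factor of rank $1-1+\LL=\LL$. The twist and the shift in the statement of the theorem contribute $\LL^{|S|}$.

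We now sum over the cuts $S\neq E$, which form a finite \'etale cover of $Z$. We find that the larger supports contribute $\eta\cdot c'$ to $[K|_Z]$, where $c'\in\mathcal{F}[\LL]$ has degree at most $n$ and
\begin{equation}\label{eq:larger}
\rk c'=\#\{\text{cuts }S\neq E\}\cdot\LL^n.
\end{equation}

\emph{Step 3: the difference.} Write $c-c'=\sum_{j\leq n}c_j\LL^j$ with $c_j\in\mathcal{F}$. By~\eqref{eq:total} and~\eqref{eq:larger},
\begin{equation}\label{eq:difference}
\sum_j(-1)^j[\cL^j]=\eta\sum_{j\leq n}c_j\LL^j,\qquad\rk(c-c')=\begin{cases}\LL^n&\text{if }G\text{ is bipartite},\\0&\text{otherwise}.\end{cases}
\end{equation}
Suppose that $c\neq c'$, and let $j$ be minimal with $c_j\neq0$. The weight $2j$ part of~\eqref{eq:difference} reads $c_j\LL^j=[\cL^{2j}]$. So $c_j$ is the class of a nonzero local system, and has positive rank. This forces $G$ to be bipartite and $j=n$. Hence $K_Z=0$ if $G$ is not bipartite. If $G$ is bipartite, then $c-c'=[\varepsilon]\LL^n$ for a local system $\varepsilon$ of rank one. Comparing weights in~\eqref{eq:difference} gives
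\[
K_Z|_Z\simeq\bigoplus_i\big(\varepsilon\otimes\ext^iH_G\big)(-n)[-2n-i].
\]

\emph{Step 4: the rank one factor.} It remains to identify $\varepsilon$. Since $H_G$ is symplectic of rank $2(d-n)$, we have $\cL^{2d}=\varepsilon(-d)$. Near $Z$, this is a direct summand of $R^{2d}f_*\QQ$ that is supported on $Z$. The stalks of $R^{2d}f_*\QQ(d)$ have bases indexed by the components of the fibers. Each $m^x\xi$ lying in $\oP^\pm$ defines a local section of this sheaf, whose value at a point is the component that it meets. Let $e=vw$ be an edge of $G$. By $(*)$, a combination of these sections vanishes on the stratum obtained by contracting $e$ if and only if $m_vm_w$ acts on it by $-1$. Hence $\varepsilon\subset\varepsilon_G^\pm$. Both have rank one, so they are equal.
\end{proof}

Finally, we relate the supports to the period map.

\begin{corollary}
The maximal proper supports of $Rf_*\IC_{\oP^\pm}$ are the irreducible components of $\overline{\FS}_n$ for $n=1,\ldots,g-1$. The indeterminacy locus of $\overline{p}_g^V$ is the union of the maximal proper supports of codimension at least two.
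\end{corollary}

\begin{proof}
A connected bipartite graph with an edge has at least two vertices. Removing an edge from a spanning tree splits the vertex set into two connected parts. Contracting each part gives the graph of some $\FS_n$, which is bipartite. So every proper support lies in a component of some $\overline{\FS}_n$, and these components are supports. Every nontrivial contraction of the graph of $\FS_n$ has one vertex, and is bipartite only if it has no edges. So these components are maximal among the proper supports. The last statement follows from~\cite{ABH,Vol}, since $\FS_n$ has codimension $n$.
\end{proof}

\section*{Appendix: the supports in genus 4}

We list the terms of Theorem~\ref{thm:support} for $g=4$, the case considered in~\cite{Zak}. They are indexed by the connected bipartite weighted graphs with positive vertex genera and $|E(G)|+\sum_v(g(v)-1)=3$. There are ten such graphs. The last column gives the number of irreducible components of the fiber of $\oP^\pm$ over $R_G$.

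\begin{center}
\begin{tabular}{llccc}
Graph&Vertex genera&Codimension&$\rk H_G$&Components\\
\hline
One vertex&$(4)$&0&6&1\\
Single edge ($\FS_1$)&$(1,3)$, $(2,2)$&1&4&2\\
Double edge ($\FS_2$)&$(1,2)$&2&2&2\\
Path with two edges&$(2,1,1)$, $(1,2,1)$&2&2&4\\
Triple edge ($\FS_3$)&$(1,1)$&3&0&2\\
Double edge with a pendant edge&$(1,1,1)$&3&0&4\\
Path with three edges&$(1,1,1,1)$&3&0&8\\
Star with three edges&$(1,1,1,1)$&3&0&8
\end{tabular}
\end{center}

The triangle with vertex genera $(1,1,1)$ also defines an independent stratum, over which the fiber has four components. It is not a support. Its four components are accounted for by the summand with full support and by the three branches of $\overline{\FS}_2$ that pass through it.

\end{document}
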